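\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true, citecolor=black, linkcolor=black]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}[section]
\theoremstyle{remark}
\newtheorem{remark}{Remark}[section]
\newtheorem{example}{Example}[section]

\newcommand{\step}[1]{\medskip\noindent\textbf{#1.}}
\newcommand{\Pone}{\ensuremath{\mathsf{\#P_1}}}
\newcommand{\FP}{\ensuremath{\mathsf{FP}}}
\newcommand{\FOtwo}{\ensuremath{\text{FO}^2}}
\newcommand{\fomc}{\mathsf{FOMC}}
\newcommand{\ufomc}{\mathsf{UFOMC}}
\newcommand{\Gram}{\mathsf{Gram}}
\newcommand{\Prof}{\mathsf{Profile}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Unlabeled First Order Model Counting for Two-variable Logic:\\ Counting Graphs up to Isomorphism is \Pone{}-hard}
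\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
The models of a fixed two-variable sentence over a domain of size $n$ can be counted in time polynomial in $n$. We study what happens when the models are counted up to isomorphism. The basic case is the number $g_n$ of unlabeled graphs on $n$ vertices, and Wilf conjectured in 1982 that it cannot be computed in time polynomial in $n$. We prove that computing $g_n$ is \Pone{}-hard, and that $n!\,g_n$ is \Pone{}-complete, under polynomial-time Turing reductions. Wilf's conjecture is therefore equivalent to $\Pone\not\subseteq\FP$, and it holds unless $\mathsf{E}=\mathsf{NE}$. The hardness extends to tournaments, digraphs and binary relations, as part of a dichotomy for a class of universal two-variable sentences, and to connected and self-complementary graphs. We also locate the precision at which it sets in. For every $\varepsilon>0$ it is \Pone{}-hard to compute $g_n$ with relative error $2^{-n^{1+\varepsilon}}$, while relative error $2^{-n\log^2 n}$ can be achieved in polynomial time.
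\end{abstract}

\section{Introduction}

We consider the First-Order Model Counting Problem (FOMC). A sentence is fixed, the input is an integer $n$ in unary, and the output is the number of models of the sentence over $\{1,\dots,n\}$. Together with its weighted version (WFOMC), the problem underlies lifted probabilistic inference. It also provides a common language for enumerative combinatorics, where Wilf \cite{Wil82} proposed to regard an algorithm running in time polynomial in $n$ as an answer to a counting question.

Polynomial-time algorithms exist for the two-variable fragment \FOtwo{} \cite{VdB11,VMD14}, for its extension by counting quantifiers \cite{Kuz21}, and for further extensions by an axiom such as a linear order or connectedness \cite{TK23,KKWW24}. Lower bounds are stated in terms of \Pone{}, Valiant's class of counting problems with unary input \cite{Val79}. There are \Pone{}-hard sentences with three variables \cite{BVGS15}, with two variables and two linear orders \cite{KKKWW25,TKZ26}, and with two variables and a unary function \cite{Kuz26}.

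Each of these hard sentences has a Turing machine or a tile set written into it. The results thus delimit logical fragments, but they do not show that any of the classical sequences of combinatorics is hard. Kuang, K\r{u}la, Ku\v{z}elka, Wang and Wang \cite{KKKWW25} point to the need for more \Pone{}-complete problems, and ask whether unweighted counting for two-variable logic with axioms can supply them.

A prominent candidate is the number $g_n$ of graphs on $n$ vertices up to isomorphism,
\[
1,\ 2,\ 4,\ 11,\ 34,\ 156,\ 1044,\ 12346,\ \dots,
\]
which is the number of non-isomorphic models of the \FOtwo{} sentence
\[
\Psi_{graph}=\forall x\,\lnot E(x,x)\ \land\ \forall x\forall y\,\bigl(E(x,y)\to E(y,x)\bigr).
\]
The theory of Redfield and P\'olya \cite{Red27,Pol37} expresses $g_n$ as a sum over the partitions of $n$, which can be evaluated in time $2^{O(\sqrt n)}$. Wilf \cite{Wil82} conjectured that no polynomial-time algorithm exists. The question is Problem~3.8 in Klazar's survey \cite{Kla08} and Conjecture~1.1 in Pak's survey \cite{Pak18}, where Pak expresses the view that the conjecture is false.

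The obstacle to a hardness proof is that the problem offers no visible place to put a computation. It has no weights and no auxiliary relations, and the only thing a reduction can choose is the number of vertices.

\subsection{Our Contributions}

Our main result is that \emph{computing $g_n$ is \Pone{}-hard} (Theorem~\ref{thm:main}). Since $n!\,g_n$ belongs to \Pone{}, Wilf's conjecture holds if and only if $\Pone\not\subseteq\FP$ (Corollary~\ref{cor:wilf}). In particular it holds unless $\mathsf E=\mathsf{NE}$. We do not prove the conjecture unconditionally; that would separate $\mathsf{\#P}$ from \FP{}.

The computation is hidden in the cycle lengths of automorphisms. The number of graphs fixed by a permutation depends on the greatest common divisors of its cycle lengths, and we make use of this in three steps.
\begin{enumerate}
\item We encode a hard tiling problem by a constant number of integer partitions. Cells become primes, and adjacent pairs of cells become products of two primes. The only constraints needed are on sizes, numbers of parts, and sums of greatest common divisors.
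\item We merge these partitions into a single partition, described by a constant number of linear statistics.
\item We show that an oracle for $g_n$ can evaluate P\'olya's sum with any constant number of these statistics prescribed. To gain one statistic, we pad the permutation with $N$ cycles of the same length. As a function of $N$, the restricted sum then has an asymptotic expansion whose terms are sorted by the new statistic. For polynomially large $N$ the first terms occupy disjoint blocks of digits, so they can be read off exactly. The result is a sum of the same kind, and the procedure can be repeated.
\end{enumerate}

The proof applies to every universal \FOtwo{} sentence that constrains elements and pairs separately and leaves at least two choices for a pair. This covers tournaments, digraphs and binary relations. Hardness for connected and for self-complementary graphs follows (Corollary~\ref{cor:classes}). Moreover, the reduction uses only the leading $n^{1+\varepsilon}$ of the roughly $n^2/2$ bits of $g_n$, for any fixed $\varepsilon>0$.

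On the positive side, we record two simple facts that show how far the hardness extends. All other sentences of the above form are tractable, which gives a dichotomy (Theorem~\ref{thm:dichotomy}). Also, $g_n$ can be computed with relative error $2^{-n\log^2n}$ in polynomial time (Theorem~\ref{thm:approx}), so the exponent $1+\varepsilon$ cannot be replaced by $1$ unless $\Pone\subseteq\FP$.

\subsection{Related Work}

The closest work is that of Ku\v{z}elka \cite{Kuz26}, who reduces unlabeled counting to labeled counting by adding an automorphism to the structure. Separately, he constructs a \Pone{}-complete two-variable sentence with a unary function. His reduction is an upper bound on the complexity of unlabeled counting, whereas we prove a lower bound. In another direction, Garrabrant and Pak \cite{GP15} obtain a conditional lower bound for counting the permutations that avoid a specially constructed set of patterns.

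Our reduction starts from the tiling problem of \cite{KKKWW25}. The formula for the number of unlabeled structures is classical \cite{Red27,Pol37,Dav53,HP73}. The positive definiteness of the greatest common divisor as a bilinear form comes from Smith's factorization \cite{Smi76,BL89}. Interpolation and the recovery of several numbers from the digits of one are standard tools in counting complexity \cite{Val79}. The first round of our third step is the known asymptotic expansion of $g_n$, due to Oberschelp \cite{Obe67} and Wright \cite{Wri69}, and our approximation algorithm is a truncation of that expansion. The new point is to use the expansion as a reduction and to iterate it around permutations other than the identity.

\section{Preliminaries}

We write $[n]=\{1,\dots,n\}$ and $(x)_t=x(x-1)\cdots(x-t+1)$. Logarithms are binary, and $0^0=1$.

\subsection{Labeled and Unlabeled First Order Model Counting}

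Sentences use equality and finitely many unary and binary relations. A \emph{1-type} assigns truth values to all atoms $P(x)$ and $R(x,x)$. A \emph{2-table} assigns truth values to all atoms $R(x,y)$ and $R(y,x)$. A 2-table is \emph{symmetric} if exchanging $x$ and $y$ leaves it unchanged.

\begin{definition}[Labeled and Unlabeled Model Counting]
For a sentence $\Psi$, $\fomc(\Psi,n)$ is the number of models of $\Psi$ over $[n]$, and $\ufomc(\Psi,n)$ is the number of their isomorphism classes.
\end{definition}

\begin{definition}[Decoupled Sentence]
A sentence is \emph{decoupled} if it has the form
\[
\forall x\,\theta(x)\ \land\ \forall x\forall y\,\bigl(x\ne y\to\psi(x,y)\bigr),
\]
where $\theta$ is quantifier-free and $\psi$ is a Boolean combination of atoms $R(x,y)$ and $R(y,x)$. Let $\alpha$ be the number of 1-types satisfying $\theta$, and $q$ the number of 2-tables satisfying $\psi(x,y)\land\psi(y,x)$. Let $\beta$ be $\alpha$ times the number of symmetric tables among these $q$. We call $(\alpha,\beta,q)$ the \emph{parameters} of the sentence. The sentence is \emph{nondegenerate} if $\alpha\ge1$ and $q\ge2$.
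\end{definition}

\begin{example}\label{ex:classes}
Nondegenerate decoupled sentences define the following classes. Digraphs have no loops.
\begin{center}
\begin{tabular}{l|c}
Class & $(\alpha,\beta,q)$\\ \hline
graphs & $(1,2,2)$\\
tournaments & $(1,0,2)$\\
oriented graphs & $(1,1,3)$\\
digraphs & $(1,2,4)$\\
binary relations & $(2,4,4)$\\
ordered pairs of digraphs on a common vertex set & $(1,4,16)$
\end{tabular}
\end{center}
\end{example}

\subsection{Partitions and P\'olya's Formula}

Except in Theorem~\ref{thm:dichotomy}, we fix a nondegenerate decoupled sentence $\Psi$ with parameters $(\alpha,\beta,q)$. We write $U(n)=\ufomc(\Psi,n)$ and $U(0)=1$. A reader interested only in $g_n$ may take $\alpha=1$ and $\beta=q=2$.

A \emph{partition} $\lambda$ is a finite, possibly empty, multiset of positive integers, called its \emph{parts}. Its \emph{size} $|\lambda|$ is the sum of its parts, $\ell(\lambda)$ is their number, and $m_a(\lambda)$ is the multiplicity of $a$. Sums and products over $a\in\lambda$ count multiplicities. We write $\lambda+\mu$ for the multiset union and $\delta_a$ for the partition with the single part $a$. Thus $N\delta_a$ has $N$ parts equal to $a$. The partition $M\circ\lambda$ is obtained by multiplying every part of $\lambda$ by $M$.

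Let $z_\lambda=\prod_a a^{m_a(\lambda)}m_a(\lambda)!$. If $|\lambda|=n$, then $n!/z_\lambda$ permutations of $[n]$ have cycle type $\lambda$. Hence
\begin{equation}\label{eq:z}
\sum_{|\lambda|=n}1/z_\lambda=1.
\end{equation}
Define
\[
\ip\lambda\mu=\sum_{a\in\lambda}\sum_{b\in\mu}\gcd(a,b),
\]
and extend this bilinearly to finite integer combinations of the $\delta_a$. Note that $\ip\lambda{\delta_1}=\ell(\lambda)$ and $\ip\lambda\mu\le|\lambda|\,\ell(\mu)\le|\lambda||\mu|$.

\begin{lemma}[\cite{Smi76,BL89}]\label{lem:pd}
If $\xi=\sum_a c_a\delta_a$ is nonzero, then $\ip\xi\xi>0$.
\end{lemma}

\begin{proof}
We have $\gcd(a,b)=\sum_{d\mid a,\,d\mid b}\varphi(d)$, where $\varphi$ is Euler's function. Therefore $\ip\xi\xi=\sum_d\varphi(d)\bigl(\sum_{a:\,d\mid a}c_a\bigr)^2$. The largest $d$ with $c_d\neq0$ contributes a positive term.
\end{proof}

Let $\lambda$ have parts $a_1,\dots,a_\ell$, of which $\mathrm{odd}(\lambda)$ are odd and $\mathrm{even}(\lambda)$ are even. Its \emph{weight} is
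\[
W(\lambda)=\frac{\alpha^{\mathrm{odd}(\lambda)}\,\beta^{\mathrm{even}(\lambda)}\,q^{e(\lambda)}}{z_\lambda},
\qquad\text{where}\quad
e(\lambda)=\sum_{i<j}\gcd(a_i,a_j)+\sum_i\Bigl\lfloor\frac{a_i-1}2\Bigr\rfloor .
\]

\begin{lemma}[P\'olya's Formula, see \cite{Dav53,HP73}]\label{lem:polya}
$U(n)=\sum_{|\lambda|=n}W(\lambda)$.
\end{lemma}

\begin{proof}
A model fixed by a permutation is specified by a 1-type for each cycle and a 2-table for each orbit of unordered pairs. Between two cycles of lengths $a$ and $b$ there are $\gcd(a,b)$ orbits, each with $q$ choices. Within a cycle of length $a$ there are $\lfloor(a-1)/2\rfloor$ orbits with $q$ choices. If $a$ is even, there is also the orbit of antipodal pairs, whose table must be symmetric. So a permutation of type $\lambda$ fixes $z_\lambda W(\lambda)$ models, and Burnside's lemma gives the formula.
\end{proof}

We use the following properties of the weight.
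\begin{itemize}
\item[(W1)] $|\lambda|!\,W(\lambda)$ is a non-negative integer. It is zero exactly when $\beta=0$ and $\lambda$ has an even part.
\item[(W2)] $e(\lambda)\le\ip\lambda\lambda/2$, and $U(n)\le\alpha^nq^{\binom n2}$.
\item[(W3)] If $\lambda$ and $\mu$ have no common part, then $W(\lambda+\mu)=W(\lambda)W(\mu)\,q^{\ip\lambda\mu}$.
\item[(W4)] If $M$ is odd, then $W(M\circ\lambda)=W(\lambda)\,M^{-\ell(\lambda)}q^{(M-1)\ip\lambda\lambda/2}$.
\end{itemize}
The first three follow directly from the definitions. For (W4), multiplication by $M$ preserves parities, multiplies $z_\lambda$ by $M^{\ell(\lambda)}$ and each greatest common divisor by $M$, and increases $\lfloor(a-1)/2\rfloor$ by $(M-1)a/2$. Applying (W4) to $N\delta_1$ gives, for odd $M$,
\begin{equation}\label{eq:rect}
W(N\delta_M)=\frac{\alpha^N\,q^{(MN^2-N)/2}}{M^N\,N!}.
\end{equation}

\subsection{Complexity}

All input numbers are written in unary. Outputs are integers or fractions written in binary. A function belongs to \Pone{} if its value at $n$ is the number of accepting paths of a fixed nondeterministic polynomial-time machine on input $1^n$. By a \emph{reduction} we mean a deterministic polynomial-time Turing reduction. A problem is \emph{\Pone{}-hard} if every function in \Pone{} reduces to it, and \emph{\Pone{}-complete} if it also belongs to \Pone{}.

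An integer-valued function $\widetilde U$ has \emph{relative error $\eta(n)$} if $|\widetilde U(n)-U(n)|\le\eta(n)U(n)$ for all sufficiently large $n$. Computing $U$ with relative error $\eta$ is \Pone{}-hard if every such function is \Pone{}-hard.

\begin{lemma}[\cite{Boo74,GOR00}]\label{lem:collapse}
If $\Pone\subseteq\FP$, then $\mathsf E=\mathsf{NE}$ and $\mathsf{PH}\subseteq\oplus\mathsf P$.
\end{lemma}

\begin{remark}\label{rem:member}
By Burnside's lemma, $n!\,U(n)$ is the number of pairs consisting of a model over $[n]$ and one of its automorphisms. Such a pair can be guessed and checked in polynomial time, so $n!\,U(n)$ belongs to \Pone{}.
\end{remark}

\section{Hardness of Unlabeled Model Counting}

In this section we prove that $U$ is \Pone{}-hard. We introduce two intermediate problems, $\Gram_r$ and $\Prof_k$, and establish the chain of reductions
\[
\text{tiling}\ \le\ \Gram_r\ \le\ \Prof_{2^r}\ \le\ \Prof_{2^r-1}\ \le\ \cdots\ \le\ \Prof_0=U .
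\]
The number $r$ depends only on a fixed tile set, so the chain has constant length.

\subsection{The Tiling Problem}\label{sec:tiling}

Let $\mathcal T$ be a finite set of tiles and $R_H,R_V\subseteq\mathcal T\times\mathcal T$. A \emph{tiling} of a square grid puts a tile in each cell so that each tile and its right neighbor form a pair in $R_H$, and each tile and its lower neighbor form a pair in $R_V$.

\begin{lemma}[1-1-N-M Counting Tiling Problem {\cite[Lemma 3.2]{KKKWW25}}]\label{lem:tiling}
There are $\mathcal T,R_H,R_V$ and tiles $t_1,t_2,t_3,t_4\in\mathcal T$ for which the following problem is \Pone{}-hard. Given positive integers $n,m$ in unary, count the tilings of the square grid of side $n+m+2$ whose first row is $t_1\,t_2\,t_3^{\,n}\,t_4^{\,m}$.
\end{lemma}

We fix such a tile set and read a tiling row by row as a word, with an extra bit that marks the last column. Let $w=n+m+2$, $N=w^2$ and $\Sigma=\mathcal T\times\{0,1\}$. Define three relations on $\Sigma$, none of which depends on $n$ or $m$:
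\begin{itemize}
\item $\Gamma_0$ is equality;
\item $\Gamma_1$ relates $(t,c)$ to $(t',c')$ if $c=1$ or $(t,t')\in R_H$;
\item $\Gamma_w$ relates $(t,c)$ to $(t',c')$ if $c=c'$ and $(t,t')\in R_V$.
\end{itemize}
A word $x_1\cdots x_N$ over $\Sigma$ is \emph{valid} if it begins with
\begin{equation}\label{eq:prefix}
(t_1,0)\,(t_2,0)\,(t_3,0)^n\,(t_4,0)^{m-1}\,(t_4,1)
\end{equation}
and $(x_i,x_{i+h})\in\Gamma_h$ for all $h\in\{1,w\}$ and $i\in[N-h]$. In a valid word the bit is $1$ exactly at the positions divisible by $w$. Erasing the bits is therefore a bijection from valid words to the tilings of Lemma~\ref{lem:tiling}.

\subsection{The Gram Problem}

\begin{definition}[Gram Problem]
The \emph{Gram type} of a tuple of partitions $(\lambda_1,\dots,\lambda_r)$ is the list of the numbers
\[
|\lambda_i|,\quad \ell(\lambda_i),\quad m_1(\lambda_i)\quad(i\in[r]),\qquad\qquad \ip{\lambda_i}{\lambda_j}\quad(1\le i\le j\le r).
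\]
For fixed $r$, the problem $\Gram_r$ takes a list $\sigma$ of non-negative integers in unary and asks for
\[
Z(\sigma)=\sum_{(\lambda_1,\dots,\lambda_r)\text{ of Gram type }\sigma}\ \prod_{i=1}^rW(\lambda_i).
\]
\end{definition}

A Gram type has only a constant number of entries, yet it determines whether each of the following conditions holds.
\begin{itemize}
\item[(C1)] An entry of the Gram type has a prescribed value.
\item[(C2)] A linear equation $\sum_ic_i\lambda_i=0$ holds. By Lemma~\ref{lem:pd} this means $\sum_{i,j}c_ic_j\ip{\lambda_i}{\lambda_j}=0$.
\item[(C3)] Every part of $\lambda_i$ is coprime to every part of $\lambda_j$, written $\lambda_i\perp\lambda_j$. This means $\ip{\lambda_i}{\lambda_j}=\ell(\lambda_i)\ell(\lambda_j)$.
\item[(C4)] The parts of $\lambda_i$ are pairwise coprime. This means $\ip{\lambda_i}{\lambda_i}=|\lambda_i|+\ell(\lambda_i)(\ell(\lambda_i)-1)$.
\end{itemize}

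\begin{lemma}\label{lem:gram}
There is a constant $r\ge3$ such that $\Gram_r$ is \Pone{}-hard.
\end{lemma}

\begin{proof}
Given $n$ and $m$, we count the valid words of Section~\ref{sec:tiling}. We build a system of conditions (C1)--(C4) on variables that range over partitions. The number of variables will not depend on $n$ or $m$. A \emph{solution} is an assignment of partitions \emph{of nonzero weight} that meets all conditions.

Let $p_1<p_2<\cdots$ be the sequence of all primes if $\beta>0$, and of all odd primes if $\beta=0$. By (W1), a partition has nonzero weight exactly when all prime factors of its parts occur in this sequence.

\step{Fixing Intervals of Primes}
For a given $j\ge1$, impose on a variable $X$ the conditions
\[
\ell(X)=j,\qquad m_1(X)=0,\qquad |X|=p_1+\dots+p_j,
\]
and require its parts to be pairwise coprime. In a solution, the least prime factors of the parts are $j$ distinct members of our sequence. Their sum is at least $p_1+\dots+p_j$ and at most $|X|$. Hence the only solution is $X=\delta_{p_1}+\dots+\delta_{p_j}$.

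Taking the difference of two such variables by (C2), we can force a variable to equal any interval $\delta_{p_{i+1}}+\dots+\delta_{p_j}$. In the same way we can force it to equal a sum of two intervals. Below we use such partitions as constants. Each use adds a bounded number of variables, whose values are uniquely determined.

\step{Fixing the Adjacencies}
Let $K$ be the least positive integer with
\begin{equation}\label{eq:K}
p_{K+1}^3>N\,p_{K+2N}^2 .
\end{equation}
We have $p_i>i$ and, by Chebyshev's bound, $p_i=O(i\log i)$. So \eqref{eq:K} holds when $K$ is a large constant times $N^2$, and the least $K$ can be found in polynomial time. Position $i\in[N]$ of the word receives the two primes
\[
a_i=p_{K+i}\qquad\text{and}\qquad b_i=p_{K+2N+1-i}.
\]
Note that $a_1<\dots<a_N<b_N<\dots<b_1$. For each $h\in\{0,1,w\}$, the partition
\[
V_h=\sum_{i=1}^{N-h}\bigl(\delta_{a_i}+\delta_{b_{i+h}}\bigr)
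\]
is a sum of two intervals. We add a variable $E_h$, require its parts to be pairwise coprime, and impose
\begin{equation}\label{eq:E}
\ell(E_h)=N-h,\qquad \ip{E_h}{V_h}=\sum_{p\in V_h}(N-h+p-1),\qquad |E_h|=\sum_{i=1}^{N-h}a_ib_{i+h}.
\end{equation}
We claim that the only solution is
\begin{equation}\label{eq:Esol}
E_h=\sum_{i=1}^{N-h}\delta_{a_ib_{i+h}}.
\end{equation}

If a prime $p$ divides exactly $d_p$ parts of $E_h$, then $\ip{E_h}{\delta_p}=\ell(E_h)+(p-1)d_p$. This shows that \eqref{eq:Esol} is a solution. In any solution $d_p\le1$ by coprimality, so \eqref{eq:E} forces $d_p=1$ for all $p\in V_h$. No part is divisible by three primes of $V_h$, because $|E_h|\le Nb_1^2<a_1^3$ by \eqref{eq:K}. There are $2(N-h)$ primes and $N-h$ parts, so every part is divisible by exactly two of them. This splits $V_h$ into pairs, and $|E_h|$ is at least the sum of the products of these pairs.

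Among all ways of pairing an even number of distinct reals, the sum of products has a unique minimizer. It pairs the smallest with the largest, the second smallest with the second largest, and so on. Indeed, suppose that the smallest number $a$ and the largest number $b$ lie in different pairs $\{a,x\}$ and $\{b,y\}$. Replacing these by $\{a,b\}$ and $\{x,y\}$ lowers the sum by $(b-x)(y-a)>0$, and the assertion follows by induction. For $V_h$ the minimizer pairs $a_i$ with $b_{i+h}$. The last condition in \eqref{eq:E} therefore forces this pairing, and forces each part to equal the product of its pair. This proves the claim.

\step{Writing the Word}
For each letter $x\in\Sigma$ we add variables $A_x$ and $B_x$, and require
\[
\sum_{x\in\Sigma}A_x=\sum_{i=1}^N\delta_{a_i},\qquad\qquad\sum_{x\in\Sigma}B_x=\sum_{i=1}^N\delta_{b_i}.
\]
The solutions of these equations correspond bijectively to pairs of words $x_1\cdots x_N$ and $y_1\cdots y_N$, where $a_i\in A_{x_i}$ and $b_i\in B_{y_i}$. For each $h\in\{0,1,w\}$ and $(x,y)\in\Gamma_h$ we add a variable $E_{h,x,y}$, and require
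\[
\sum_{(x,y)\in\Gamma_h}E_{h,x,y}=E_h,\qquad
E_{h,x,y}\perp A_{x'}\ \text{ for all }x'\ne x,\qquad
E_{h,x,y}\perp B_{y'}\ \text{ for all }y'\ne y .
\]
The coprimality conditions allow the part $a_ib_{i+h}$ in $E_{h,x,y}$ exactly when $(x,y)=(x_i,y_{i+h})$. So the new conditions can be met if and only if $(x_i,y_{i+h})\in\Gamma_h$ for all $h$ and all $i\in[N-h]$, and then in only one way. For $h=0$ this says that the two words are equal. For $h\in\{1,w\}$ it gives the adjacency constraints of a valid word.

Finally, the prefix \eqref{eq:prefix} consists of at most five runs of equal letters. For a run of the letter $x$ at positions $i,\dots,j$, we require $\delta_{a_i}+\dots+\delta_{a_j}\perp A_{x'}$ for all $x'\ne x$. The solutions of the whole system now correspond bijectively to the valid words.

\step{Obtaining the Number of Tilings}
Let $\lambda_1,\dots,\lambda_r$ be all the variables; $r\ge3$ is a constant. The variables $A_x$, the variables $B_x$, and for each $h$ the variables $E_{h,x,y}$ have prescribed sums. All other variables are uniquely determined. Hence in every solution $\lambda_1+\dots+\lambda_r$ equals the same partition $\nu$. This partition is known to us, has size polynomial in $N$, and satisfies $W(\delta_a)\ne0$ for all $a\in\nu$.

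In a solution, the parts of each $\lambda_i$ are distinct and pairwise coprime. By (W3),
\[
W(\lambda_i)=q^{\binom{\ell(\lambda_i)}2}\prod_{a\in\lambda_i}W(\delta_a).
\]
Let $\sigma$ range over the lists with entries at most $|\nu|^2$ that satisfy the numerical form of all our conditions. Write $\ell_i(\sigma)$ for the entry that prescribes $\ell(\lambda_i)$. Then
\[
\sum_\sigma Z(\sigma)\prod_{i=1}^r q^{-\binom{\ell_i(\sigma)}2}
=(\text{number of valid words})\cdot\prod_{a\in\nu}W(\delta_a).
\]
Since $r$ is constant, the sum has polynomially many terms. The lemma follows from Lemma~\ref{lem:tiling}.
\end{proof}

\subsection{Implementing Gram Types by a Single Partition}

We next replace the tuple by one partition, and the quadratic statistics by linear ones.

\begin{definition}[Profile Problem]
Let $\mathbf M=(M_1,\dots,M_k)$ be a list of odd positive integers, with $M_1=1$ if $k\ge1$. The \emph{profile} of a partition $\lambda$ is the vector
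\[
\pi_{\mathbf M}(\lambda)=\bigl(|\lambda|,\ \ip\lambda{\delta_{M_1}},\,m_{M_1}(\lambda),\ \dots,\ \ip\lambda{\delta_{M_k}},\,m_{M_k}(\lambda)\bigr).
\]
For fixed $k\ge0$, the problem $\Prof_k$ takes $\mathbf M$ and a vector $v$ in unary and asks for
\[
F_{\mathbf M}(v)=\sum_{\pi_{\mathbf M}(\lambda)=v}W(\lambda).
\]
\end{definition}

The profile is additive under the union of partitions. For $k\ge1$ its second coordinate is $\ell(\lambda)$. By Lemma~\ref{lem:polya}, $\Prof_0$ is the problem of computing $U$.

\begin{lemma}\label{lem:merge}
For every fixed $r\ge3$, $\Gram_r$ reduces to $\Prof_{2^r}$.
\end{lemma}

\begin{proof}
Let the input $\sigma$ prescribe
\begin{equation}\label{eq:linear}
|\lambda_i|=n_i,\qquad\ell(\lambda_i)=\ell_i,\qquad m_1(\lambda_i)=f_i\qquad(i\in[r]),
\end{equation}
together with the inner products. Let $n$ be the maximum of $2$ and all entries of $\sigma$. For an array $G=(G_{ij})_{i\le j}$ with entries in $\{0,\dots,n^2\}$, let $Z_G$ be the sum of $\prod_iW(\lambda_i)$ over the tuples that satisfy \eqref{eq:linear} and $\ip{\lambda_i}{\lambda_j}=G_{ij}$. Every tuple satisfying \eqref{eq:linear} contributes to exactly one $Z_G$, and $Z(\sigma)$ is one of these numbers. We compute all of them with one query.

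Put $\Delta=\prod_in_i!$. By (W1) and (W2), each $\Delta Z_G$ is a non-negative integer, at most $\prod_in_i!\,U(n_i)=2^{O(n^2)}$. Let $L=cn^2$, where the even constant $c\ge4$ is so large that $\Delta Z_G<q^{L/2}$ always holds. By Bertrand's postulate we can find primes $P_1,\dots,P_r$ with
\[
L^{2^i}<P_i<2L^{2^i}.
\]
They are distinct, odd and larger than $n$. Let $Q=P_1\cdots P_r$ and $Q_i=Q/P_i$. As $r$ is constant, $Q$ is polynomial in $n$.

\step{Merging the Partitions}
Let $\mathbf M$ list the $2^r$ divisors of $Q$, starting with $1$. Let $v$ be the profile that prescribes, for every $d\mid Q$,
\[
|\lambda|=\sum_iQ_in_i,\qquad
\ip\lambda{\delta_d}=\sum_i\ell_i\gcd(Q_i,d),\qquad
m_d(\lambda)=\begin{cases}f_i,&d=Q_i,\\0,&d\notin\{Q_1,\dots,Q_r\}.\end{cases}
\]
We claim that
\begin{equation}\label{eq:merge}
(\lambda_1,\dots,\lambda_r)\ \longmapsto\ \lambda=Q_1\circ\lambda_1+\dots+Q_r\circ\lambda_r
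\end{equation}
is a bijection from the tuples satisfying \eqref{eq:linear} to the partitions of profile $v$.

In such a tuple every part $a$ is at most $n$, and hence coprime to $Q$. So $\gcd(Q_ia,d)=\gcd(Q_i,d)$ for $d\mid Q$, and $Q_ia$ divides $Q$ only if $a=1$. It follows that $\lambda$ has profile $v$. The map is injective because $\gcd(Q_ia,Q)=Q_i$ identifies $i$.

Conversely, let $\lambda$ have profile $v$, and let $\bar\lambda$ arise from $\lambda$ by replacing each part $a$ with $\gcd(a,Q)$. For $d\mid Q$ we have $\ip{\bar\lambda}{\delta_d}=\ip\lambda{\delta_d}$. Thus $\bar\lambda-\sum_i\ell_i\delta_{Q_i}$ is a combination of the $\delta_d$ with $d\mid Q$ that is orthogonal to all of them. By Lemma~\ref{lem:pd} it is zero. Grouping the parts of $\lambda$ by their greatest common divisor with $Q$, we get $\lambda=\sum_iQ_i\circ\lambda_i$ with $\ell(\lambda_i)=\ell_i$ and $m_1(\lambda_i)=f_i$. Comparing sizes,
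\[
\sum_iQ_i\bigl(|\lambda_i|-n_i\bigr)=0 .
\]
Reducing modulo $P_i$ gives $|\lambda_i|\equiv n_i\pmod{P_i}$. Since $0\le n_i<P_i$, this implies $|\lambda_i|\ge n_i$. All terms of the sum are then non-negative, so $|\lambda_i|=n_i$ for all $i$. This proves the claim.

\step{Separating the Inner Products}
Put $\kappa_{ii}=(Q_i-1)/2$, and $\kappa_{ij}=\gcd(Q_i,Q_j)=Q/(P_iP_j)$ for $i<j$. The summands in \eqref{eq:merge} have no common parts. Since the parts of the $\lambda_i$ are coprime to $Q$, we have $\ip{Q_i\circ\lambda_i}{Q_j\circ\lambda_j}=\kappa_{ij}\ip{\lambda_i}{\lambda_j}$ for $i<j$. By (W3) and (W4),
\begin{equation}\label{eq:blocks}
\Delta\cdot\prod_iQ_i^{\ell_i}\cdot F_{\mathbf M}(v)=\sum_G\Delta Z_G\,q^{\kappa\cdot G},
\qquad\text{where}\quad\kappa\cdot G=\sum_{i\le j}\kappa_{ij}G_{ij}.
\end{equation}

Each $\kappa_{ij}$ lies between $QL^{-h}/8$ and $QL^{-h}$, where $h=2^i$ if $i=j$ and $h=2^i+2^j$ if $i<j$. These values of $h$ are distinct even numbers. So when the $\kappa_{ij}$ are sorted, each is at least $L^2/8\ge L$ times the previous one. Also, $r\ge3$ gives $\kappa_{ij}\ge(P_1-1)/2\ge L$. Let $G\ne G'$, and let $\kappa^*$ be the largest $\kappa_{ij}$ with $G_{ij}\ne G'_{ij}$. Then
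\[
|\kappa\cdot G-\kappa\cdot G'|\ \ge\ \kappa^*\Bigl(1-n^2\sum_{i\ge1}L^{-i}\Bigr)\ \ge\ \frac{\kappa^*}2\ \ge\ \frac L2 .
\]
Hence the integers $\Delta Z_G<q^{L/2}$ occupy disjoint blocks of digits, at known positions, in the base-$q$ expansion of \eqref{eq:blocks}. We read off the required one.
\end{proof}

\subsection{Implementing Profiles by Padding}

It remains to compute the profile sums from $U$. We gain the coordinates of the profile one modulus at a time.

\begin{lemma}\label{lem:pad}
For every fixed $k\ge1$, $\Prof_k$ reduces to $\Prof_{k-1}$. Moreover, for every $\varepsilon>0$, $\Prof_1$ reduces to every function that approximates $U(n)$ with relative error $2^{-n^{1+\varepsilon}}$.
\end{lemma}

The idea is to query a profile for which the heaviest partitions have almost all parts equal to $M_k$. For $k=1$ it is enough to prescribe a large size. For $k\ge2$ we can already prescribe the number of parts as well, and hence their average.

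\begin{proof}
Write $M=M_k$. Let $\pi$ and $F$ be the profile and the sum for the shorter list $(M_1,\dots,M_{k-1})$, so that the oracle gives $F$. Let $u=\pi(\delta_M)$. Call a partition \emph{free} if it has no part $M$, and define
\[
H(v,\gamma)=\sum_{\substack{\mu\text{ free},\ \pi(\mu)=v,\\ \ip\mu{\delta_M}=\gamma}}W(\mu).
\]
Splitting off the parts equal to $M$ and using (W3), we get
\[
F_{\mathbf M}(v,\gamma,m)=H(v-mu,\gamma-mM)\cdot W(m\delta_M)\cdot q^{m(\gamma-mM)} .
\]
So it suffices to compute a given value $H(v_0,\gamma_0)$.

\step{Padding}
Let $\tau(\lambda)=|\lambda|$ if $k=1$, and $\tau(\lambda)=\ell(\lambda)$ if $k\ge2$. In both cases $\tau$ is a coordinate of $\pi$, $\tau(\delta_M)=1$ and $\ell(\lambda)\le\tau(\lambda)$. In particular $\ip\lambda{\delta_M}\le M\tau(\lambda)$. Let $t_0$ be the $\tau$-coordinate of $v_0$, and put
\[
v=v_0-t_0u,\qquad\qquad j_0=Mt_0-\gamma_0 .
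\]
We may assume that $v_0\ge0$ and $j_0\ge0$, since otherwise $H(v_0,\gamma_0)=0$. The vector $v$ may have negative entries. Let $s$ be its first coordinate; for $k=1$ we have $M=1$ and $s=0$. Finally let
\[
B=\max\{M,\,|s|,\,t_0,\,j_0,\,\alpha,\,\beta\},
\]
which is polynomial in the length of the input.

For $N\ge B$, let $\Omega_N$ be the set of partitions $\lambda$ with $\pi(\lambda)=v+Nu$. They satisfy $\ell(\lambda)\le\tau(\lambda)=N$ and $|\lambda|=MN+s$. The members of $\Omega_N$ are exactly the partitions
\begin{equation}\label{eq:decomp}
\lambda=\mu+(N-t)\delta_M,\qquad\text{where }0\le t\le N,\ \ \mu\text{ is free},\ \ \pi(\mu)=v+tu,
\end{equation}
and this representation is unique. Here $\tau(\mu)=t$ and $|\mu|=Mt+s$. Define the \emph{level} of $\lambda$ as
\[
j=MN-\ip\lambda{\delta_M}=Mt-\ip\mu{\delta_M},
\]
so that $0\le j\le MN$. Let $Y_j(N)$ be the sum of $W(\lambda)/W(N\delta_M)$ over all $\lambda\in\Omega_N$ of level $j$. One query gives us
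\[
X(N)=\frac{F(v+Nu)}{W(N\delta_M)}=\sum_{j\ge0}Y_j(N).
\]

\step{Two Inequalities}
We show that every $\lambda\in\Omega_N$ of level $j$, written as in \eqref{eq:decomp}, satisfies
\begin{align}
t&\le2j+B,\label{eq:t}\\
\ip\lambda\lambda&\le MN^2+2BN-\frac{Nj}{2B}.\label{eq:energy}
\end{align}

Suppose that $k=1$. All parts of $\mu$ are at least $2$, so $j=|\mu|-\ell(\mu)\ge t/2$. Also $\ip\lambda\lambda\le|\lambda|\,\ell(\lambda)=N(N-j)$. Both inequalities follow.

Suppose that $k\ge2$. Then $\mu$ has $t$ parts, none equal to $M$, and $\sum_{a\in\mu}(a-M)=s$. Moreover,
\[
j=\sum_{a\in\mu}\bigl(M-\gcd(a,M)\bigr)\ \ge\sum_{a\in\mu,\ a<M}(M-a).
\]
Therefore
\[
t\le\sum_{a\in\mu}|a-M|=s+2\sum_{a\in\mu,\ a<M}(M-a)\le s+2j,
\]
which gives \eqref{eq:t}. For \eqref{eq:energy}, recall that $\lambda$ has exactly $N$ parts, and put
\[
d_a=\sum_{b\in\lambda}\bigl(a+b-2\gcd(a,b)\bigr).
\]
Then $d_M=MN+|\lambda|-2(MN-j)=s+2j$. Each summand of $d_a$ is at least $|a-b|$, so for $a\ne M$ we have
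\[
d_a\ \ge\ \bigl|Na-|\lambda|\bigr|\ =\ |N(a-M)-s|\ \ge\ N-B .
\]
Since $j\le BN$, in both cases $d_a\ge j/B-B$. Summing over $a\in\lambda$ gives
\[
2N|\lambda|-2\ip\lambda\lambda=\sum_{a\in\lambda}d_a\ \ge\ N\Bigl(\frac jB-B\Bigr).
\]
Together with $|\lambda|\le MN+B$, this proves \eqref{eq:energy}.

\step{Evaluating the Low Levels}
For $\lambda$ as in \eqref{eq:decomp}, (W3) gives $W(\lambda)=W(\mu)\,W((N-t)\delta_M)\,q^{(N-t)(Mt-j)}$. Substituting \eqref{eq:rect}, we obtain
\[
\frac{W(\lambda)}{W(N\delta_M)}=W(\mu)\,c_{t,j}\,(N)_t\,q^{-Nj},
\qquad\text{where}\quad c_{t,j}=\Bigl(\frac M\alpha\Bigr)^tq^{\,tj-(Mt^2-t)/2}.
\]
The exponent in $c_{t,j}$ is an integer because $M$ is odd. By \eqref{eq:decomp} and \eqref{eq:t}, for all $N\ge2j+B$,
\begin{equation}\label{eq:low}
Y_j(N)=A_j(N)\,q^{-Nj},\qquad\text{where}\quad A_j(x)=\sum_{t=0}^{2j+B}H(v+tu,Mt-j)\,c_{t,j}\,(x)_t .
\end{equation}
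The polynomial $A_j$ does not depend on $N$. Since $t_0\le B$, the coefficient of $(x)_{t_0}$ in $A_{j_0}$ is $H(v_0,\gamma_0)\,c_{t_0,j_0}$. It is therefore enough to determine $A_{j_0}$.

Put
\[
J=40B^2,\qquad T=2J+B,\qquad D=(BT+B)!\ \alpha^T q^{BT^2}.
\]
For $j\le J$, the partitions $\mu$ counted in \eqref{eq:low} have size at most $BT+B$. By (W1) and (W2), the coefficients of $DA_j$ in the basis $(x)_t$ are non-negative integers with $B^{O(1)}$ bits. So $D\bigl(1+\sum_{j\le J}A_j(N)\bigr)\le2^{\mathrm{poly}(B)}N^T$. Consequently there is an integer $N_0\ge T$, given by a fixed polynomial in $B$, such that all $N\ge N_0$ satisfy
\begin{align}
2BN&\le q^{N/(16B)},\label{eq:N1}\\
D\Bigl(1+\sum_{j\le J}A_j(N)\Bigr)&\le q^N/10 .\label{eq:N2}
\end{align}

\step{Bounding the High Levels}
For $\lambda$ as in \eqref{eq:decomp} we have $z_\lambda=z_\mu M^{N-t}(N-t)!$. We also have $\alpha^{\mathrm{odd}(\lambda)}\beta^{\mathrm{even}(\lambda)}\le B^N\le q^{BN}$ and $\alpha\ge1$. By (W2), \eqref{eq:rect} and \eqref{eq:energy},
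\[
\frac{W(\lambda)}{W(N\delta_M)}
\ \le\ \frac{M^t(N)_t}{z_\mu}\,q^{BN+\ip\lambda\lambda/2-(MN^2-N)/2}
\ \le\ \frac{(BN)^t}{z_\mu}\,q^{2BN+N/2-Nj/(4B)} .
\]
For a fixed $t$ all the partitions $\mu$ have the same size, so their values $1/z_\mu$ sum to at most $1$ by \eqref{eq:z}. Summing over $t\le2j+B$ and then using \eqref{eq:N1}, we get for every $j\ge0$
\begin{equation}\label{eq:high}
Y_j(N)\ \le\ (2BN)^{2j+B}\,q^{2BN+N/2-Nj/(4B)}\ \le\ q^{3BN-Nj/(8B)} .
\end{equation}
By \eqref{eq:N1} the last bound shrinks by a factor of at least $2$ when $j$ increases by one. Hence, for every integer $J'\ge0$,
\begin{equation}\label{eq:tail}
\sum_{j>J'}Y_j(N)\ \le\ q^{3BN-NJ'/(8B)} .
\end{equation}
For $J'=J$ the right-hand side is $q^{-2BN}$.

\step{Reading Off the Answer}
Let $N\ge N_0$. By \eqref{eq:low},
\begin{equation}\label{eq:split}
Dq^{Nj_0}X(N)=\sum_{j\le j_0}DA_j(N)\,q^{N(j_0-j)}+\sum_{j_0<j\le J}DA_j(N)\,q^{-N(j-j_0)}+Dq^{Nj_0}\sum_{j>J}Y_j(N).
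\end{equation}
The first term on the right is an integer congruent to $DA_{j_0}(N)$ modulo $q^N$. The second lies in $[0,1/10]$ by \eqref{eq:N2}. The third is non-negative and at most $(q^N/10)\,q^{BN}q^{-2BN}\le1/10$. Moreover $0\le DA_{j_0}(N)<q^N$. So we obtain $DA_{j_0}(N)$ by rounding the left-hand side to the nearest integer and reducing modulo $q^N$.

We do this for $N=N_0,\dots,N_0+T$. As $A_{j_0}$ has degree at most $T$, interpolation gives its coefficients, and hence $H(v_0,\gamma_0)$. All queries have polynomial length in unary, and all numbers involved have polynomially many bits. This proves the first statement.

\step{Allowing Inexact Answers}
By \eqref{eq:low}, \eqref{eq:N2} and \eqref{eq:tail}, we have $DX(N)\le q^N/10$. The left-hand side of \eqref{eq:split} is thus at most $q^{(B+1)N}/10$. A relative error of at most $q^{-(B+1)N}$ in the oracle's answer changes it by at most $1/10$, which does not affect the rounding. For $k=1$ the query is $U(N)$, and $2^{-N^{1+\varepsilon}}\le q^{-(B+1)N}$ as soon as $N^\varepsilon\ge(B+1)\log q$. We ensure this by taking a larger polynomial for $N_0$.
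\end{proof}

\begin{example}
Consider graphs, with $k=1$. The free partitions of levels $0$, $1$ and $2$ are the empty one, $\delta_2$, $\delta_3$ and $2\delta_2$, with weights $1$, $1$, $2/3$ and $2$. Equation~\eqref{eq:low} gives
\[
g_N=\frac{2^{\binom N2}}{N!}\Bigl(1+2(N)_2\,2^{-N}+\bigl(\tfrac{16}3(N)_3+8(N)_4\bigr)2^{-2N}+\cdots\Bigr),
\]
the beginning of the classical expansion \cite{Obe67,HP73}. The coefficient of $(N)_t\,2^{-Nj}$ reveals the total weight of the free partitions of size $t$ with $t-j$ parts. This is how the first round gains control of the number of cycles.
\end{example}

We can now state the main result.

\begin{theorem}\label{thm:main}
Let $\Psi$ be a nondegenerate decoupled sentence. Then $\ufomc(\Psi,n)$ is \Pone{}-hard to compute, and $n!\cdot\ufomc(\Psi,n)$ is \Pone{}-complete. For every $\varepsilon>0$, computing $\ufomc(\Psi,n)$ with relative error $2^{-n^{1+\varepsilon}}$ is also \Pone{}-hard. In particular, this holds for the numbers of unlabeled graphs, tournaments, oriented graphs, digraphs and binary relations on $n$ elements.
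\end{theorem}

\begin{proof}
Take the constant $r$ of Lemma~\ref{lem:gram}. Apply Lemma~\ref{lem:merge}, and then Lemma~\ref{lem:pad} for $k=2^r,\dots,1$. A constant number of polynomial-time reductions compose to a polynomial-time reduction. Only the last one queries $U$, and it tolerates the stated error. Membership in \Pone{} is Remark~\ref{rem:member}.
\end{proof}

\begin{corollary}[Wilf's Conjecture]\label{cor:wilf}
The following statements are equivalent.
\begin{enumerate}
\item The number $g_n$ of unlabeled graphs can be computed in time polynomial in $n$.
\item $\Pone\subseteq\FP$.
\item For every first-order sentence $\Phi$, $\fomc(\Phi,n)$ can be computed in time polynomial in $n$.
\end{enumerate}
In particular, Wilf's conjecture is true if $\mathsf E\ne\mathsf{NE}$ or if $\mathsf{PH}\not\subseteq\oplus\mathsf P$.
\end{corollary}

\begin{proof}
The first statement implies the second by Theorem~\ref{thm:main}. The second implies the third because a model can be guessed and checked in polynomial time. The third implies the first because graphs with a distinguished automorphism are the models of a first-order sentence, and there are $n!\,g_n$ of them over $[n]$. The last assertion follows from Lemma~\ref{lem:collapse}.
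\end{proof}

\begin{remark}
In the language of \cite{KKKWW25}, let $\mathrm{Aut}(P,E)$ be the axiom that the binary relation $P$ is the graph of an automorphism of $E$. Then the \emph{unweighted} count $\fomc(\Psi_{graph}\land\mathrm{Aut}(P,E),n)=n!\,g_n$ is \Pone{}-complete, with no relations besides $P$ and $E$. Equivalently, the two-variable sentence with a unary function that \cite{Kuz26} associates with $\Psi_{graph}$ is already \Pone{}-complete.
\end{remark}

The hardness passes to other classes of graphs.

\begin{corollary}\label{cor:classes}
It is \Pone{}-hard to count the unlabeled $n$-vertex graphs in each of the following classes:
\begin{enumerate}
\item connected graphs;
\item self-complementary graphs;
\item any class closed under isomorphism that, for some $\varepsilon>0$ and all large $n$, omits at most $2^{\binom n2-n^{1+\varepsilon}}$ of the graphs on $[n]$, for example the non-planar or the non-bipartite graphs.
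\end{enumerate}
\end{corollary}

\begin{proof}
If $c_n$ counts the connected unlabeled graphs, then $\sum_{n\ge0}g_nx^n=\prod_{n\ge1}(1-x^n)^{-c_n}$. So $g_n$ can be computed from $c_1,\dots,c_n$ in polynomial time.

By Read's formula \cite{Rea63}, the number of self-complementary graphs on $4n$ vertices is $\sum_{|\lambda|=n}4^{\ip\lambda\lambda-\ell(\lambda)}/z_\lambda$. Since $2e(\lambda)=\ip\lambda\lambda-\ell(\lambda)-\mathrm{even}(\lambda)$, this is $U(n)$ for the parameters $(1,4,16)$ of Example~\ref{ex:classes}.

For the third item, note that $g_n\ge2^{\binom n2}/n!$. The unlabeled count of the class therefore approximates $g_n$ with relative error $n!\,2^{-n^{1+\varepsilon}}$, which is at most $2^{-n^{1+\varepsilon/2}}$ for large $n$.
\end{proof}

\section{Tractability of Degenerate Sentences and of Lower Precision}

We complement Theorem~\ref{thm:main} by showing that its hypothesis on the sentence is necessary and that its precision is nearly optimal.

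\subsection{The Dichotomy}

\begin{theorem}\label{thm:dichotomy}
Let $\Psi$ be any decoupled sentence with parameters $(\alpha,\beta,q)$. If $\alpha=0$ or $q\le1$, then $\ufomc(\Psi,n)$ can be computed in time polynomial in $n$. Otherwise it is \Pone{}-hard.
\end{theorem}

\begin{proof}
If $\alpha=0$ or $q=0$, there are no models with more than one element. Suppose that $\alpha\ge1$ and $q=1$. The set of allowed 2-tables is closed under exchanging $x$ and $y$, so its only member is symmetric. A model is then determined up to isomorphism by the number of elements of each 1-type, and $\ufomc(\Psi,n)=\binom{n+\alpha-1}{n}$. The remaining case is Theorem~\ref{thm:main}.
\end{proof}

\subsection{The Approximation Algorithm}

\begin{theorem}\label{thm:approx}
For every nondegenerate decoupled sentence, $U(n)$ can be computed with relative error $2^{-n\log^2n}$ in time polynomial in $n$.
\end{theorem}

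\begin{proof}
We use the proof of Lemma~\ref{lem:pad} with $k=1$, $v_0=0$, $\gamma_0=0$ and $N=n$. Then $B=\max\{\alpha,\beta\}$ is a constant, $\Omega_n$ consists of all partitions of size $n$, and the level of $\lambda$ is $n-\ell(\lambda)$. Inequality \eqref{eq:tail} holds for all large $n$.

Let $J'=8B(3B+\lceil\log^2n\rceil)$. The algorithm sums $W(\lambda)$ over the partitions of level at most $J'$ and rounds up. Since $U(n)$ is an integer, the output lies between this partial sum and $U(n)$. By \eqref{eq:tail}, the omitted weight is at most
\[
q^{-n\log^2n}\,W(n\delta_1)\ \le\ 2^{-n\log^2n}\,U(n).
\]
Subtracting $1$ from every part and discarding zeros maps the partitions of level $j$ injectively to the partitions of size $j$, of which there are $2^{O(\sqrt j)}$. As $J'=O(\log^2n)$, the sum has $n^{O(1)}$ terms, and they can be listed and evaluated in polynomial time.
\end{proof}

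\section{Discussions}

For labeled models the boundary of tractability lies between two and three variables. For unlabeled models it lies between one and two: unlabeled counting for one-variable logic over unary relations is tractable \cite{Kuz26}, while a single unconstrained binary relation is hard. The natural next question is a dichotomy for all of \FOtwo{}. The first case that our proof does not cover is that of $0$-$1$ matrices up to permutations of rows and of columns. There the weight depends on the inner product of two different partitions, and our use of Lemma~\ref{lem:pd} to impose linear equations has no direct counterpart.

The degree of our reduction is a very large constant, because each of the $2^r$ rounds of padding enlarges the input polynomially. Theorem~\ref{thm:main} rules out time $2^{n^{o(1)}}$ for $g_n$ unless every function in \Pone{} can be computed that fast. It does not say whether the $2^{O(\sqrt n)}$ time of P\'olya's formula can be improved.

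Finally, the reduction reads only the leading digits of $g_n$. It gives no information about the trailing digits, and we do not know the complexity of computing $g_n$ modulo a fixed odd prime.

\begin{thebibliography}{KKKWW25}

\bibitem[BL89]{BL89}
S.~Beslin and S.~Ligh.
Greatest common divisor matrices.
\emph{Linear Algebra and its Applications}, 118, 1989.

\bibitem[Boo74]{Boo74}
R.~V. Book.
Tally languages and complexity classes.
\emph{Information and Control}, 26, 1974.

\bibitem[BVGS15]{BVGS15}
P.~Beame, G.~Van den Broeck, E.~Gribkoff, and D.~Suciu.
Symmetric weighted first-order model counting.
In \emph{PODS}, 2015.

\bibitem[Dav53]{Dav53}
R.~L. Davis.
The number of structures of finite relations.
\emph{Proceedings of the American Mathematical Society}, 4, 1953.

\bibitem[GOR00]{GOR00}
J.~Goldsmith, M.~Ogihara, and J.~Rothe.
Tally NP sets and easy census functions.
\emph{Information and Computation}, 158, 2000.

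\bibitem[GP15]{GP15}
S.~Garrabrant and I.~Pak.
Pattern avoidance is not P-recursive.
arXiv:1505.06508, 2015.

\bibitem[HP73]{HP73}
F.~Harary and E.~M. Palmer.
\emph{Graphical Enumeration}.
Academic Press, 1973.

\bibitem[KKKWW25]{KKKWW25}
Q.~Kuang, V.~K\r{u}la, O.~Ku\v{z}elka, Y.~Wang, and Y.~Wang.
Weighted first order model counting for two-variable logic with axioms on two relations.
arXiv:2508.11515, 2025.

\bibitem[KKWW24]{KKWW24}
Q.~Kuang, O.~Ku\v{z}elka, Y.~Wang, and Y.~Wang.
Bridging weighted first order model counting and graph polynomials.
arXiv:2407.11877, 2024.

\bibitem[Kla08]{Kla08}
M.~Klazar.
Overview of some general results in combinatorial enumeration.
arXiv:0803.4292, 2008.

\bibitem[Ku\v{z}21]{Kuz21}
O.~Ku\v{z}elka.
Weighted first-order model counting in the two-variable fragment with counting quantifiers.
\emph{Journal of Artificial Intelligence Research}, 70, 2021.

\bibitem[Ku\v{z}26]{Kuz26}
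O.~Ku\v{z}elka.
Unary functions, automorphisms, and unlabeled first-order model counting.
arXiv:2608.30580, 2026.

\bibitem[Obe67]{Obe67}
W.~Oberschelp.
Kombinatorische Anzahlbestimmungen in Relationen.
\emph{Mathematische Annalen}, 174, 1967.

\bibitem[Pak18]{Pak18}
I.~Pak.
Complexity problems in enumerative combinatorics.
In \emph{Proceedings of the International Congress of Mathematicians}, 2018. Expanded version: arXiv:1803.06636.

\bibitem[P\'ol37]{Pol37}
G.~P\'olya.
Kombinatorische Anzahlbestimmungen f\"ur Gruppen, Graphen und chemische Verbindungen.
\emph{Acta Mathematica}, 68, 1937.

\bibitem[Rea63]{Rea63}
R.~C. Read.
On the number of self-complementary graphs and digraphs.
\emph{Journal of the London Mathematical Society}, 38, 1963.

\bibitem[Red27]{Red27}
J.~H. Redfield.
The theory of group-reduced distributions.
\emph{American Journal of Mathematics}, 49, 1927.

\bibitem[Smi76]{Smi76}
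H.~J.~S. Smith.
On the value of a certain arithmetical determinant.
\emph{Proceedings of the London Mathematical Society}, 7, 1875--76.

\bibitem[TK23]{TK23}
J.~T\'oth and O.~Ku\v{z}elka.
Lifted inference with linear order axiom.
In \emph{AAAI}, 2023.

\bibitem[TKZ$^+$26]{TKZ26}
J.~T\'oth, Q.~Kuang, K.~Zou, V.~K\r{u}la, Y.~Wang, Y.~Wang, and O.~Ku\v{z}elka.
Weighted first-order model counting over ordered domains.
arXiv:2608.10877, 2026.

\bibitem[Val79]{Val79}
L.~G. Valiant.
The complexity of enumeration and reliability problems.
\emph{SIAM Journal on Computing}, 8, 1979.

\bibitem[VdB11]{VdB11}
G.~Van den Broeck.
On the completeness of first-order knowledge compilation for lifted probabilistic inference.
In \emph{NIPS}, 2011.

\bibitem[VMD14]{VMD14}
G.~Van den Broeck, W.~Meert, and A.~Darwiche.
Skolemization for weighted first-order model counting.
In \emph{KR}, 2014.

\bibitem[Wil82]{Wil82}
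H.~S. Wilf.
What is an answer?
\emph{American Mathematical Monthly}, 89, 1982.

\bibitem[Wri69]{Wri69}
E.~M. Wright.
The number of graphs on many unlabelled nodes.
\emph{Mathematische Annalen}, 183, 1969.

\end{thebibliography}

\end{document}
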